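\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[margin=1.08in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ddb}{i\partial\overline\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\overline{\mathbb D}}
\newcommand{\eps}{\varepsilon}

\title{The Diameter Gap for Sasaki--Einstein Manifolds}
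\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed Sasaki--Einstein manifold. We prove that the diameter of $M$ is bounded below, and its first Laplace eigenvalue is bounded above, by positive constants depending only on the dimension. This settles the Sasaki--Einstein case of a conjecture of Collins--Jafferis--Vafa--Xu--Yau in every dimension, with no assumption on the Reeb flow or the fundamental group. We also show that all simply connected Sasaki--Einstein manifolds of a given dimension have infinitely many eigenvalues in common. The algebraic input is Birkar's theorem on complements.

We then determine, up to a factor polynomial in the dimension, the diameter of the Sasaki--Einstein metrics on Brieskorn--Pham links with pairwise coprime exponents. It follows that the optimal diameter bound decays at least doubly exponentially with the dimension, already on homotopy spheres.
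\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a closed connected Einstein manifold, normalized by $\Ric(g)=(\dim M-1)g$. Myers' theorem gives $\diam(M)\le\pi$, and Lichnerowicz's theorem gives $\lambda_1(M)\ge\dim M$ for the first positive eigenvalue of the Laplacian. Collins--Jafferis--Vafa--Xu--Yau conjectured bounds in the opposite direction: $\diam(M)$ should be bounded below, and $\lambda_1(M)$ above, in terms of the dimension alone \cite[Conjecture~1]{CJVXY}.

On the physical side, this is the problem of scale separation. The eigenvalues of $M$ determine the masses of the spin-two Kaluza--Klein modes on $\mathrm{AdS}\times M$, and a bound for $\lambda_1$ prevents these modes from decoupling. The basic supersymmetric examples are the \emph{Sasaki--Einstein} manifolds, that is, the links of Ricci-flat K\"ahler cones.

On the geometric side, the difficulty is collapse. The volume can be arbitrarily small, as lens spaces show, so volume comparison gives no lower bound for the diameter. For quotients of round spheres, a bound was proved by Greenwald \cite{Greenwald}, and Gorodski--Lange--Lytchak--Mendes found one that is independent of the dimension \cite{GLLM}. For K\"ahler--Einstein manifolds, the conjecture follows from the integrality of the top power of $c_1$ \cite{CJVXY}. For Sasaki--Einstein manifolds, the paper \cite{CJVXY} treats Brieskorn--Pham links in all dimensions and, in dimension five, the (quasi-)regular case and the irregular toric case. It uses the observation of Gauntlett--Martelli--Sparks--Yau \cite{GMSY} that homogeneous holomorphic functions on the cone restrict to eigenfunctions on the link. There are infinitely many families to consider, even on a fixed sphere \cite{LST}.

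In this paper $M$ is an arbitrary closed connected Sasaki--Einstein manifold of dimension $2n-1$, with $n\ge2$. We ask whether the conjectured bounds hold for $M$, and how they depend on $n$.

The first question has a positive answer.

\begin{theorem}\label{thm:gap}
For every $n\ge2$ there is a positive integer $N=N(n)$ such that every Sasaki--Einstein manifold $M$ of dimension $2n-1$ satisfies
\[
\diam(M)\ge\frac1{(n+1)\sqrt{nN}},
\qquad
\lambda_k(M)\le16\,n^3(n+1)^2N\,k^2\quad(k\ge1).
\]
\end{theorem}

In particular, Sasaki--Einstein manifolds of a fixed dimension cannot collapse to a point. The integer $N$ is the one in Birkar's theorem on complements \cite{Birkar} in dimension $n-1$, and we do not make it explicit. We apply that theorem to quotients of the cone by circle actions approximating the Reeb flow. The resulting anticanonical sections have zeros, and a gradient estimate keeps these zeros at a definite distance from the points where the norm is largest.

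The same construction gives an exact statement about the spectrum.

\begin{theorem}\label{thm:common}
If $M$ in Theorem~\ref{thm:gap} is simply connected, then its cone carries a nonzero holomorphic function that is homogeneous of degree exactly $nN$. Consequently, each of the numbers
\[
knN\,(knN+2n-2),\qquad k=1,2,\dots,
\]
is an eigenvalue of every simply connected Sasaki--Einstein manifold of dimension $2n-1$.
\end{theorem}

We make no claim about general Einstein metrics. The method does cover two further classes. For the first of them, the integrality argument for smooth K\"ahler--Einstein manifolds is not available.

\begin{corollary}\label{cor:other}
A positive lower bound for the diameter, depending only on the dimension, holds for:
\begin{enumerate}[label=\textup{(\alph*)}]
\item compact K\"ahler--Einstein orbifolds with a fixed positive Einstein constant;
\item closed simply connected spin manifolds of dimension different from $6$ and $7$ that satisfy $\Ric(g)=(\dim M-1)g$ and carry a nonzero real Killing spinor.
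\end{enumerate}
\end{corollary}

In view of \cite{GLLM}, one might expect a bound independent of $n$. This fails by a wide margin. Let $n\ge3$, let $2\le a_0<\dots<a_n$ be pairwise coprime integers, and put
\begin{equation}\label{eq:epsA}
\eps=\sum_{i=0}^n\frac1{a_i}-1,\qquad A=\sum_{i=0}^na_i .
\end{equation}
The link $M(\mathbf a)$ of the singularity $\{z_0^{a_0}+\dots+z_n^{a_n}=0\}$ is a homotopy sphere of dimension $2n-1$ \cite{Brieskorn}. Improving a result of Boyer--Galicki--Koll\'ar \cite{BGK}, Ghigi--Koll\'ar \cite{GK} proved that if $0<\eps<n/a_n$, then $M(\mathbf a)$ has a Sasaki--Einstein metric whose Reeb field generates the weighted circle action.

\begin{theorem}\label{thm:examples}
Suppose that $0<\eps<n/a_n$, and equip $M(\mathbf a)$ with such a metric.
\begin{enumerate}[label=\textup{(\alph*)}]
\item One has
\[
\frac{\sqrt{\eps A}}{(n+1)^2}\le\diam M(\mathbf a)\le105\,n\sqrt{\eps A\log(16n)} .
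\]
\item Let $s_0=2$, $s_{k+1}=s_0\cdots s_k+1$ be Sylvester's sequence, and let $\mathbf a=(s_0,\dots,s_{n-1},s_n-2)$. Then the hypothesis holds, $s_n>2^{2^{n-1}}$, and
\[
\frac1{(n+1)^2\sqrt{s_n}}\le\diam M(\mathbf a)\le200\,n\sqrt{\frac{\log(16n)}{s_n}} .
\]
\end{enumerate}
\end{theorem}

Since $\lambda_1\ge\diam^{-2}$ by Lemma~\ref{lem:eigen-gradient}, the first eigenvalues of these spheres grow doubly exponentially.

The upper bound rests on a relation between the diameter and the size of the set of K\"ahler potentials. For Ricci-flat K3 surfaces, Fu--Ouyang \cite{FO} proved a qualitative relation of this kind: the metrics collapse to a point exactly when the limiting class contains only one closed positive current. They construct potentials from a fibration of the collapsing manifold. We need constants that are explicit in the dimension, and obtain them in Section~\ref{sec:concentration} from an auxiliary Monge--Amp\`ere equation, a device used in the diameter estimates of \cite{FGS,GPSS}. In Section~\ref{sec:examples} we combine this with a quantitative estimate for Tian's $\alpha$-invariant \cite{Tian87}. Sylvester's sequence already appears in \cite{BGK,CJVXY}, and in Totaro's examples of Fano varieties with large $\alpha$-invariant \cite{Totaro}.

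\section{Background and conventions}

This section fixes the normalizations and collects the comparison estimates and the algebraic theorem that we need. A general reference for Sasaki geometry is \cite{BG}.

\subsection{Sasaki--Einstein manifolds and their cones}

Put $m=n-1$. The cone $Y=\R_{>0}\times M$, with the metric $dr^2+r^2g$, is a Ricci-flat K\"ahler manifold of complex dimension $n$. We write $J$ for its complex structure and $dV$ for its volume form, and we identify $M$ with $\{r=1\}$. The Reeb field is $\xi=J(r\partial_r)$, and $\eta=g(\xi,\cdot)$ is the contact form. The closure of the flow of $\xi$ is a compact torus $T$, with Lie algebra $\mathfrak t$. It acts on $Y$ by holomorphic isometries that commute with the dilations.

A function on $M$ is \emph{basic} if it is $T$-invariant. We extend such functions to $Y$ independently of $r$. The transverse K\"ahler form is $\omega^T=\ddb\log r$, and its Ricci form is $2n\,\omega^T$. For a basic function $u$, the Laplacian of $M$ is
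\[
\Delta u=2\,\Box u,\qquad \Box u:=\tr_{\omega^T}\ddb u .
\]
Let $\mu$ be the volume measure of $M$, normalized to have mass one. Let $D^T$ be the largest distance between two $T$-orbits, and let $0<\lambda_1^B\le\lambda_2^B\le\cdots$ be the positive eigenvalues of $-\Delta$ on basic functions. Since $M$ is not flat, $D^T>0$. Clearly
\[
D^T\le\diam(M),\qquad \lambda_k(M)\le\lambda_k^B .
\]

\subsection{Tubes and eigenfunctions}

We need the following invariant versions of the estimates of Bishop--Gromov and Cheng \cite{Cheng}.

\begin{lemma}\label{lem:tubes}
Let $O$ be a $T$-orbit and let $U_R$ be its open $R$-neighborhood. Then:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\mu(U_R)\ge\frac34\bigl(R/(2D^T)\bigr)^{2n-1}$ for $0<R\le2D^T$;
\item $\lambda_k^B\le16n^2k^2/(D^T)^2$ for every $k\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\rho=\dist(O,\cdot)$. Laplacian comparison gives $\Delta\dist(p,\cdot)^2\le4n-2$ as distributions, for each $p\in M$. This inequality is preserved by finite minima and uniform limits, so $\Delta\rho^2\le4n-2$. Put
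\[
\psi=(R^2-\rho^2)_+,\qquad I(R)=\int_M\psi\,d\mu .
\]
Testing against $\psi$ gives $\int|\nabla\psi|^2\,d\mu\le(4n-2)I(R)$. Almost everywhere on $U_R$ one has $|\nabla\psi|^2=4(R^2-\psi)$. Hence
\begin{equation}\label{eq:tube}
2R^2\mu(U_R)\le(2n+1)I(R).
\end{equation}
Since $I'(R)=2R\mu(U_R)$ almost everywhere, the ratio $I(R)/R^{2n+1}$ is nonincreasing. Now $I(2D^T)\ge3(D^T)^2$ and $\mu(U_R)\ge I(R)/R^2$, which proves (i).

By Cauchy--Schwarz, $I(R)^2\le\mu(U_R)\int\psi^2\,d\mu$. Together with \eqref{eq:tube}, this gives
\[
\int_M|\nabla\psi|^2\,d\mu\le\frac{4n^2-1}{R^2}\int_M\psi^2\,d\mu .
\]
Along a shortest geodesic between two orbits at distance $D^T$, choose $k+1$ orbits with mutual distances at least $D^T/k$. For $R=D^T/(2k)$, the corresponding functions $\psi$ are basic and are positive on disjoint sets. The min-max principle gives (ii).
\end{proof}

The next estimate is a form of the gradient estimate of Li--Yau \cite{LY}.

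\begin{lemma}\label{lem:eigen-gradient}
If $\varphi$ is a real function with $\Delta\varphi=-\lambda\varphi$, $\lambda>0$, and $\max|\varphi|=1$, then
\[
|\nabla\varphi|^2+\lambda\varphi^2\le\lambda .
\]
In particular, $\lambda_1(M)\ge\diam(M)^{-2}$ and $\lambda_1^B\ge(D^T)^{-2}$.
\end{lemma}

\begin{proof}
Let $P=|\nabla\varphi|^2+\lambda\varphi^2$. Bochner's formula gives
\[
\tfrac12\Delta P=|\nabla^2\varphi|^2-\lambda^2\varphi^2+\Ric(\nabla\varphi,\nabla\varphi).
\]
Suppose that $\nabla\varphi\ne0$ at a maximum point of $P$. There $\nabla P=0$ shows that $-\lambda\varphi$ is an eigenvalue of $\nabla^2\varphi$. Hence $\Delta P>0$, which is impossible. Thus $\max P\le\lambda$. The last assertion follows because $\varphi$ has a zero.
\end{proof}

\subsection{Complements}

We use the following special case of Birkar's theorem \cite[Theorem~1.7]{Birkar}.

\begin{theorem}[Birkar]\label{thm:birkar}
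For every $m\ge1$ there is a positive integer $N$ with the following property. Let $(V,B)$ be a projective klt pair of dimension $m$. Assume that $-(K_V+B)$ is ample and that each coefficient of $B$ has the form $1-1/k$ with $k$ a positive integer. Then there is a $\mathbb Q$-divisor $B^+\ge B$ such that $(V,B^+)$ is log canonical and $N(K_V+B^+)\sim0$.
\end{theorem}

From now on, $N$ denotes this integer for $m=n-1$.

\begin{corollary}\label{cor:orbifold-section}
Let $V$ be a compact connected complex orbifold of dimension $m$ whose orbifold anticanonical bundle has a Hermitian metric of positive curvature. Then the $N$th power of this bundle has a nonzero holomorphic section.
\end{corollary}

\begin{proof}
By Baily's theorem \cite{Baily}, the underlying space of $V$ is a normal projective variety. Let $B=\sum(1-1/k_j)B_j$ be the branch divisor. Each uniformizing chart $\pi:S\to V$ satisfies $K_S=\pi^*(K_V+B)$. Hence $-(K_V+B)$ is ample, and $(V,B)$ is klt by \cite[Proposition~5.20]{KM}.

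Theorem~\ref{thm:birkar} gives a rational section $\tau$ of $-NK_V$ with divisor $NB^+$. In each chart, $\tau$ defines a meromorphic section of $K_S^{-N}$ with divisor $N\pi^*(B^+-B)\ge0$. This section is therefore holomorphic.
\end{proof}

\section{A spherical model}

Space forms show why anticanonical sections are the appropriate objects. Let $M=S^{2n-1}/\Gamma$, where $\Gamma\subset U(n)$ is a finite diagonal group acting freely on the sphere. The least degree of a nonconstant holomorphic function on the cone can be arbitrarily large; take for $\Gamma$ a large group of scalar matrices. On the other hand,
\[
\sigma=z_1\partial_{z_1}\wedge\dots\wedge z_n\partial_{z_n}
\]
is invariant under every such $\Gamma$. Its norm is a constant multiple of $|z_1\cdots z_n|$. This function descends to $M$, with oscillation and Lipschitz constant independent of $\Gamma$. So the diameter stays bounded below while the volume tends to zero.

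For $n=2$, Corollary~\ref{cor:orbifold-section} is elementary. The orbifold is $\mathbb P^1$ with cone points of orders $k_j$, where $\sum(1-1/k_j)<2$. The $\ell$th power of its anticanonical bundle has a section exactly when
\[
2\ell-\sum_j\bigl\lceil\ell(1-1/k_j)\bigr\rceil\ge0 .
\]
With at most two cone points one can take $\ell=1$. For the orders $(2,2,k)$, $(2,3,3)$, $(2,3,4)$, $(2,3,5)$ one can take $\ell=2,3,4,6$, respectively. In the last case the section corresponds to Klein's icosahedral invariant of degree $12$, which gives the eigenvalue $168$ of the Poincar\'e sphere.

\section{Small charge implies large diameter}

We now attach a real number, the charge, to an equivariant anticanonical section, and show that it controls the diameter from below.

\subsection{The charge of a section}

\begin{lemma}\label{lem:divergence}
For $\zeta\in\mathfrak t$, the function $\delta(\zeta):=\frac12\operatorname{div}(-J\zeta)$ is constant on $Y$. It depends linearly on $\zeta$, and $\delta(\xi)=n$.
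\end{lemma}

\begin{proof}
Since $Y$ is Ricci-flat, locally $dV=i^{n^2}\Omega\wedge\overline\Omega$ with $\Omega$ holomorphic. The field $-J\zeta$ is real holomorphic, so its divergence is the real part of a local holomorphic function. The divergence is also invariant under dilations. It therefore attains its maximum, and is constant. Finally, $-J\xi=r\partial_r$ has divergence $2n$.
\end{proof}

\begin{definition}
Let $\ell\ge0$ be an integer. A nonzero holomorphic section $\sigma$ of $K_Y^{-\ell}$ is \emph{homogeneous} if there is $\chi\in\mathfrak t^*$ such that $\mathcal L_\zeta\sigma=i\chi(\zeta)\sigma$ for all $\zeta\in\mathfrak t$. Its \emph{charge} is $w=\chi(\xi)+n\ell$.
\end{definition}

Since $\sigma$ is holomorphic, $\mathcal L_{-J\zeta}\sigma=\chi(\zeta)\sigma$. The metric on $K_Y^{-1}$ is given by $dV$. Hence, away from the zeros of $\sigma$,
\begin{equation}\label{eq:weight}
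(-J\zeta)\log|\sigma|=\chi(\zeta)+\ell\,\delta(\zeta).
\end{equation}
In particular,
\begin{equation}\label{eq:h}
|\sigma|=r^wh
\end{equation}
for a nonnegative basic function $h$.

\begin{lemma}\label{lem:discrete}
Let $\sigma$ be homogeneous of charge $w$, and let $\widetilde M$ be the universal cover of $M$. Then the cone over $\widetilde M$ carries a nonzero holomorphic function of degree $w$, and $w(w+2n-2)$ is an eigenvalue of $\widetilde M$. In particular, the set of charges has no finite accumulation point.
\end{lemma}

\begin{proof}
By Myers' theorem, $\widetilde M$ is compact. The canonical bundle of its cone is flat, so it has a parallel section $\Omega$ of norm one. The holomorphic function $f=\langle\sigma,\Omega^{\ell}\rangle$ satisfies $|f|=r^wh$. Since $\xi f=i\,r\partial_rf$, the identities $r\partial_r|f|=w|f|$ and $\xi|f|=0$ imply $r\partial_rf=wf$. Moreover, $f$ is harmonic. The Laplacian of the cone is
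\[
\partial_r^2+\frac{2n-1}r\,\partial_r+\frac1{r^2}\Delta,
\]
so $\Delta f=-w(w+2n-2)f$ on $\widetilde M$.
\end{proof}

\subsection{A gradient estimate}

The Bochner computation below is standard; compare \cite{Tian90}. What matters here is that no bound on the volume enters.

\begin{proposition}\label{prop:lower}
If $Y$ carries a homogeneous section of charge $w>0$, then
\[
D^T\ge\frac1{(n+1)\sqrt w}.
\]
\end{proposition}

\begin{proof}
Normalize $\sigma$ so that $\max h=1$ in \eqref{eq:h}. Let $S\subset Y$ be a local complex hypersurface transverse to $\xi$, with the K\"ahler form $\omega^T$. Multiply the flat metric of $K_Y^{-\ell}|_S$ by $r^{-2w}$. The new metric has curvature $\kappa\,\omega^T$, where $\kappa=2w$, and the section $s=\sigma|_S$ has norm $h$.

In a unitary frame, $\nabla_{\bar k}s=0$ and $\nabla_{\bar k}\nabla_js=-\kappa\,\delta_{jk}s$. Commuting derivatives gives
\begin{align}
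\Box|s|^2&=|\nabla s|^2-m\kappa|s|^2,\label{eq:bochner1}\\
\Box|\nabla s|^2&=|\nabla^{1,0}\nabla s|^2+m\kappa^2|s|^2+\bigl(2n-(m+2)\kappa\bigr)|\nabla s|^2,\label{eq:bochner2}
\end{align}
where the term $2n$ comes from the transverse Ricci curvature. By \eqref{eq:bochner1}, $|\nabla s|^2$ is a globally defined smooth basic function. Put
\[
P=|\nabla s|^2+(m+3)\kappa|s|^2 .
\]
Equations \eqref{eq:bochner1} and \eqref{eq:bochner2} yield
\[
\Box P\ge\kappa|\nabla s|^2-m(m+2)\kappa^2|s|^2 .
\]
At a maximum point of $P$ we thus have $|\nabla s|^2\le m(m+2)\kappa$. Hence
\[
P\le(m^2+3m+3)\kappa\le(n+1)^2\kappa
\]
everywhere. Where $h>0$, its Riemannian gradient satisfies
\[
|dh|_g^2=\tfrac12|\nabla s|^2\le(n+1)^2w .
\]

The function $h$ has a zero. Otherwise $\log h$ would be a smooth basic function with $\Box\log h=-mw<0$, which is impossible at its minimum. The sets $\{h=0\}$ and $\{h=1\}$ are therefore nonempty and $T$-invariant, and their distance is at least $1/((n+1)\sqrt w)$.
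\end{proof}

\section{Sections of universal charge}

It remains to find a section whose charge is positive and bounded in terms of $n$. When the Reeb flow is not periodic, there is no quotient variety to which Theorem~\ref{thm:birkar} applies. We use nearby periodic flows instead. Their quotients need not be K\"ahler--Einstein, but they are still Fano orbifolds.

\subsection{Periodic approximations of the Reeb field}

\begin{lemma}\label{lem:periodic}
Let $\zeta\in\mathfrak t$ generate a circle, and assume that $\eta(\zeta)>0$ on $M$ and $\delta(\zeta)>0$. Then $K_Y^{-N}$ has a homogeneous section whose charge is
\[
w=\frac{N\,\delta(\zeta)}{\eta(\zeta)(p)}
\]
for some $p\in M$.
\end{lemma}

\begin{proof}
The field $-J\zeta$ commutes with the dilations and satisfies
\begin{equation}\label{eq:transverse}
(-J\zeta)\log r=\eta(\zeta)>0 .
\end{equation}
It is therefore complete, and each of its trajectories meets $M$ exactly once. Thus $\zeta$ and $-J\zeta$ generate a proper holomorphic action of $\C^*$ with finite stabilizers. The quotient $V=Y/\C^*$ is a compact complex orbifold of dimension $m$.

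Define a positive function $r_\zeta$ on $Y$ by $r_\zeta|_M=1$ and $(-J\zeta)\log r_\zeta=1$. Elements of $\C^*$ change $\log r_\zeta$ by constants, so $\ddb\log r_\zeta$ descends to $V$. The descended form is positive. Indeed, $\log r_\zeta$ and $\log r$ are defining functions of the same hypersurface $M$. Their Levi forms on $\ker\eta$ therefore differ by the positive factor $\eta(\zeta)$, and $\ker\eta$ is complementary to the $\C^*$-orbits.

Contraction with the generator of the action identifies $K_Y$, equivariantly, with the pullback of the orbifold canonical bundle of $V$. By Lemma~\ref{lem:divergence}, the volume form $r_\zeta^{-2\delta(\zeta)}dV$ is $\C^*$-invariant. It defines a metric on the orbifold anticanonical bundle of $V$. Since $Y$ is Ricci-flat, the curvature of this metric is
\[
2\delta(\zeta)\,\ddb\log r_\zeta>0 .
\]
Corollary~\ref{cor:orbifold-section} now gives a nonzero $\zeta$-invariant holomorphic section of $K_Y^{-N}$. Let $\sigma$ be one of its nonzero Fourier components for the action of $T$. Then $\sigma$ is homogeneous and $\chi(\zeta)=0$.

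Write $|\sigma|=r^wh$, and let $p\in M$ be a maximum point of $h$. At $p$ we have $d\log|\sigma|=w\,d\log r$. Evaluate this identity on $-J\zeta$. By \eqref{eq:weight} and \eqref{eq:transverse}, it becomes $N\delta(\zeta)=w\,\eta(\zeta)(p)$.
\end{proof}

\begin{proposition}\label{prop:universal}
The bundle $K_Y^{-N}$ has a homogeneous section of charge exactly $nN$.
\end{proposition}

\begin{proof}
The generators of circles are dense in $\mathfrak t$. Choose such generators $\zeta_j\to\xi$. Then $\delta(\zeta_j)\to n$, and $\eta(\zeta_j)\to1$ uniformly on $M$. For large $j$, Lemma~\ref{lem:periodic} gives homogeneous sections with charges $w_j\to nN$. By Lemma~\ref{lem:discrete}, $w_j=nN$ for all large $j$.
\end{proof}

\subsection{Proof and consequences of the diameter gap}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Propositions~\ref{prop:universal} and~\ref{prop:lower} give
\[
\diam(M)\ge D^T\ge\frac1{(n+1)\sqrt{nN}} .
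\]
The eigenvalue bounds follow from Lemma~\ref{lem:tubes}(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:common}]
Let $\sigma$ be given by Proposition~\ref{prop:universal}. Apply Lemma~\ref{lem:discrete} to $\sigma^k$, which has charge $knN$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:other}]
For (a), let $m=n-1$ be the complex dimension, and scale the metric so that $\Ric(\omega)=2n\,\omega$. Corollary~\ref{cor:orbifold-section} gives a nonzero holomorphic section of an orbifold line bundle with curvature $2nN\omega$. The proof of Proposition~\ref{prop:lower} uses only local identities and the maximum principle, so it applies in the uniformizing charts with $w=nN$.

For (b), B\"ar's classification \cite{Bar} shows that such a manifold is a round sphere or is Sasaki--Einstein.
\end{proof}

\section{Concentration of potentials implies small diameter}
\label{sec:concentration}

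We turn to upper bounds for the diameter. Let $\mathcal H$ be the set of smooth basic functions $u$ for which $\omega^T+\ddb u$ is transversely positive. We use the transverse form of Yau's theorem, due to El Kacimi-Alaoui \cite{EKA}: for every smooth positive basic function $F$ with $\int F\,d\mu=1$, there is $u\in\mathcal H$ such that
\begin{equation}\label{eq:MA}
(\omega^T+\ddb u)^m=F\,(\omega^T)^m .
\end{equation}

\begin{proposition}\label{prop:upper}
Let $\gamma>0$ and $L\ge1$. Suppose that for every $u\in\mathcal H$ there is $c\in\R$ with
\[
\int_Me^{\gamma|u-c|}\,d\mu\le L .
\]
Then
\[
\lambda_1^B\ge\frac{\gamma}{5\bigl(\log L+4n\log(16n)\bigr)},
\qquad
(D^T)^2\le\frac{80n^2\bigl(\log L+4n\log(16n)\bigr)}{\gamma}.
\]
\end{proposition}

\begin{proof}
Put $\lambda=\lambda_1^B$, and let $\varphi$ be a real basic eigenfunction for $\lambda$ with $\max|\varphi|=1$. Its zero set has measure zero. After changing the sign of $\varphi$, we may therefore assume that $\mu(\{\varphi\ge0\})\le1/2$.

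We first bound $Q:=\int\varphi_+^2\,d\mu$ from below. By Lemma~\ref{lem:eigen-gradient}, $|\varphi|\ge1/2$ within distance $R=1/(2\sqrt\lambda)$ of some orbit, and $R\le D^T$. Lemma~\ref{lem:tubes}(ii) gives $R/(2D^T)\ge1/(16n)$. Lemma~\ref{lem:tubes}(i) then gives
\[
\int_M|\varphi|\,d\mu\ge\tfrac38(16n)^{-(2n-1)} .
\]
Since $\varphi$ has mean zero,
\begin{equation}\label{eq:Q}
Q\ge\Bigl(\frac12\int_M|\varphi|\,d\mu\Bigr)^2\ge(16n)^{-4n}.
\end{equation}

Choose a smooth positive function $F$ of $\varphi$ such that $\int F\,d\mu=1$ and $F=3/2$ on $\{\varphi\ge0\}$. Let $u\in\mathcal H$ solve \eqref{eq:MA}. The arithmetic-geometric mean inequality gives
\begin{equation}\label{eq:AMGM}
\Delta u\ge2m(F^{1/m}-1)\ge2\log F>\tfrac45
\qquad\text{on }\{\varphi\ge0\}.
\end{equation}
The function $\varphi_+^2$ is of class $C^{1,1}$, and
\[
\Delta\varphi_+^2=2\lambda Q\,(p_1-p_2),
\qquad
p_1=\frac{|\nabla\varphi|^2\,\mathbf 1_{\{\varphi>0\}}}{\lambda Q},
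\qquad
p_2=\frac{\varphi_+^2}Q .
\]
Both $p_1$ and $p_2$ are probability densities with respect to $\mu$. By Lemma~\ref{lem:eigen-gradient}, both are at most $1/Q$. With $c$ as in the hypothesis, Jensen's inequality gives
\[
\gamma\int_M|u-c|\,p_j\,d\mu\le\log\int_Me^{\gamma|u-c|}p_j\,d\mu\le\log\frac LQ,
\qquad j=1,2 .
\]
Multiply \eqref{eq:AMGM} by $\varphi_+^2$ and integrate by parts. We obtain
\[
\frac45\,Q\le\int_M(u-c)\,\Delta\varphi_+^2\,d\mu\le\frac{4\lambda Q}\gamma\log\frac LQ .
\]
Together with \eqref{eq:Q}, this proves the first inequality. The second follows from Lemma~\ref{lem:tubes}(ii).
\end{proof}

\section{Examples with doubly exponentially small diameter}
\label{sec:examples}

Throughout this section, $M=M(\mathbf a)$ is as in Theorem~\ref{thm:examples}, and $\eps$ and $A$ are given by \eqref{eq:epsA}.

\subsection{The Brieskorn--Pham construction}

The cone is
\[
Y=\{z\in\C^{n+1}\setminus\{0\}:z_0^{a_0}+\dots+z_n^{a_n}=0\}.
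\]
There is $b>0$ such that the Reeb flow is $z_j\mapsto e^{ibt/a_j}z_j$. Thus $z_j$ has charge $b/a_j$.

Let $\Omega$ be the Poincar\'e residue of $dz_0\wedge\dots\wedge dz_n/\sum z_j^{a_j}$. It is a nowhere vanishing holomorphic $n$-form, and $\mathcal L_{r\partial_r}\Omega=\eps b\,\Omega$. Hence $\log|\Omega|=(\eps b-n)\log r+\beta$ for a smooth basic function $\beta$. Ricci-flatness makes $\log|\Omega|$ pluriharmonic, so $\Box\beta=-m(\eps b-n)$. It follows that $\beta$ is constant and
\begin{equation}\label{eq:b}
b=\frac n\eps,\qquad dV=\mathrm{const}\cdot i^{n^2}\Omega\wedge\overline\Omega .
\end{equation}

Put $x_j=z_j^{a_j}$ and
\[
E=\Bigl\{x\in\C^{n+1}:\sum_jx_j=0\Bigr\},\qquad\|x\|=\max_j|x_j| .
\]
The map $z\mapsto x$ identifies $E\setminus\{0\}$ with the quotient of $Y$ by the product of the groups of $a_j$th roots of unity. Since the $a_j$ are pairwise coprime, this product lies in the Reeb circle. Therefore $r$ descends to $E\setminus\{0\}$, and basic functions descend to $\mathbb P(E)$.

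Let $\mathcal P$ be the set of continuous functions $v$ on $\mathbb P(E)$ such that $\log\|x\|+v$ is plurisubharmonic on $E\setminus\{0\}$. For $v\in\mathcal P$, write $\widehat v=\max v-v$. Define $\phi$ by
\[
b\log r=\log\|x\|+\phi .
\]
If $u\in\mathcal H$, then $\log r+u$ is plurisubharmonic on $Y$. Its descent to $E\setminus\{0\}$ is continuous and is plurisubharmonic off the branch locus, hence everywhere. Consequently,
\begin{equation}\label{eq:inP}
\phi\in\mathcal P,\qquad\phi+bu\in\mathcal P\quad(u\in\mathcal H).
\end{equation}

By \eqref{eq:b}, the pushforward of $dV$ to $E$ has density proportional to $\prod_j|x_j|^{2/a_j-2}$ with respect to Lebesgue measure. This measure is homogeneous of degree $2\eps$. Let $\mu_0$ be the probability measure on $\mathbb P(E)$ obtained by restricting it to $\{\|x\|\le1\}$, projecting, and normalizing. Using $\{r\le1\}=\{\|x\|\le e^{-\phi}\}$ instead gives the pushforward of $\mu$, which we also denote by $\mu$. Hence
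\begin{equation}\label{eq:mu}
\mu=\frac{e^{2\eps\widehat\phi}\,\mu_0}{\int e^{2\eps\widehat\phi}\,d\mu_0}\le e^{2\eps\widehat\phi}\,\mu_0 .
\end{equation}

\subsection{An integrability estimate}

Let $\D$ be the closed unit disc. For $a\ge1$, let $\nu_a$ be the probability measure on $\D$ with Lebesgue density $(\pi a)^{-1}|x|^{2/a-2}$.

\begin{lemma}\label{lem:product}
Let $\Psi$ be a continuous plurisubharmonic function on $\C^m$ with $\Psi(x)\le\log^+|x|+O(1)$. Let $e_1,\dots,e_m\ge1$ and $0<\theta<2/\max_le_l$. Then
\[
\int_{\D^m}\exp\Bigl(\theta\bigl(\max_{\D^m}\Psi-\Psi\bigr)\Bigr)\,d\nu_{e_1}\cdots d\nu_{e_m}
\le\prod_{l=1}^m\frac{3^\theta}{1-\theta e_l/2}.
\]
\end{lemma}

\begin{proof}
Suppose first that $m=1$. The Riesz measure $\tau$ of $\Psi$ has mass at most one. By the Riesz representation for subharmonic functions of logarithmic growth, for $x,y\in\D$,
\[
\Psi(y)-\Psi(x)=\int_\C\log\frac{|y-t|}{|x-t|}\,d\tau(t)
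\le\int_\C\log\frac3{\min(1,|x-t|)}\,d\tau(t).
\]
Here we used $|y-t|\le2+|x-t|$. The last integrand is positive, so we may enlarge $\tau$ to a probability measure. By Jensen's inequality and Fubini's theorem, the integral in the statement is at most
\[
3^\theta\sup_{t\in\C}\int_{\D}\min(1,|x-t|)^{-\theta}\,d\nu_{e_1}(x).
\]
The density of $\nu_{e_1}$ is radially nonincreasing. By the Hardy--Littlewood rearrangement inequality, the supremum is attained at $t=0$, where the integral equals $(1-\theta e_1/2)^{-1}$.

For general $m$, let $\Psi_l(x_1,\dots,x_l)$ be the maximum of $\Psi$ over $(x_{l+1},\dots,x_m)\in\D^{m-l}$. Each $\Psi_l$ is continuous and plurisubharmonic, has the same growth bound, and satisfies $\Psi_{l-1}=\max_{x_l\in\D}\Psi_l$. Write
\[
\max_{\D^m}\Psi-\Psi=\sum_{l=1}^m(\Psi_{l-1}-\Psi_l),
\]
and apply the one-variable estimate successively in $x_m,\dots,x_1$.
\end{proof}

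\begin{proposition}\label{prop:integrability}
If $\eps\le1$, then every $v\in\mathcal P$ satisfies
\[
\int_{\mathbb P(E)}e^{\widehat v/A}\,d\mu_0\le8n^8 .
\]
\end{proposition}

\begin{proof}
For $j\ne k$, let $W_{jk}\subset\mathbb P(E)$ be the set where $|x_j|\ge|x_k|\ge|x_i|$ for all $i\ne j,k$. These $n(n+1)$ sets cover $\mathbb P(E)$. Fix $j$ and $k$, normalize $x_j=1$, and use $x'=(x_i)_{i\ne j,k}\in\C^m$ as coordinates. Then $x_k=-1-\sum_{i\ne j,k}x_i$, and $W_{jk}\subset\D^m$.

Put $\nu=\prod_{i\ne j,k}\nu_{a_i}$. Integration along the complex lines through the origin of $E$ shows that, on $\D^m$,
\[
\mu_0=C\,\|x\|^{-2\eps}|x_k|^{2/a_k-2}\,\nu
\]
for a constant $C>0$. On $\D^m$ one has $|x_k|\le\|x\|\le n$, so the density is at least $Cn^{-4}$. Since $\mu_0$ has mass one, $C\le n^4$. On $W_{jk}$ one has $\|x\|=1$ and $|x_k|\ge1/n$. Therefore
\begin{equation}\label{eq:chart}
\mu_0\le n^6\nu\qquad\text{on }W_{jk}.
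\end{equation}

Let $\Phi=\log\|x\|+v$, extended plurisubharmonically to the origin of $E$. Let $\Psi(x')$ be its restriction to $\{x_j=1\}$. In the coordinates $(x_i)_{i\ne k}$ on $E$, the set $\{\|x\|=1\}$ lies in the closed unit polydisc. The maximum of $\Phi$ on this polydisc is attained on the distinguished boundary. Since $\Phi(e^{it}x)=\Phi(x)$, it is attained at a point with $x_j=1$. Thus $\max v\le\max_{\D^m}\Psi$. As $v=\Psi$ on $W_{jk}$, we get
\[
\widehat v\le\max_{\D^m}\Psi-\Psi\qquad\text{on }W_{jk}.
\]

Apply Lemma~\ref{lem:product} with $\theta=1/A$. We have $3^{m/A}\le2$ and $\prod_i\bigl(1-a_i/(2A)\bigr)\ge1/2$. By \eqref{eq:chart}, the integral of $e^{\widehat v/A}$ over $W_{jk}$ is at most $4n^6$. Summing over $j$ and $k$ proves the proposition.
\end{proof}

\subsection{The diameter of the links}

\begin{proof}[Proof of Theorem~\ref{thm:examples}\textup{(a)}]
By \eqref{eq:b}, the function $z_n$ has charge $n/(\eps a_n)$. Since $A\le(n+1)a_n$, Proposition~\ref{prop:lower} gives
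\[
\diam(M)\ge\frac{\sqrt{\eps a_n}}{(n+1)\sqrt n}\ge\frac{\sqrt{\eps A}}{(n+1)^2}.
\]

If $8\eps A>1$, the upper bound follows from Myers' theorem. Assume that $8\eps A\le1$. Let $u\in\mathcal H$ and put $v=\phi+bu$. By \eqref{eq:inP}, both $\phi$ and $v$ belong to $\mathcal P$. There is a constant $c$ such that $b(u-c)=\widehat\phi-\widehat v$. Set
\[
\gamma=\frac b{4A}=\frac n{4\eps A}.
\]
Using \eqref{eq:mu}, the inequality $2\eps\le1/(4A)$, Cauchy--Schwarz, and Proposition~\ref{prop:integrability}, we find
\[
\int_Me^{\gamma|u-c|}\,d\mu\le\int_{\mathbb P(E)}e^{(\widehat\phi+\widehat v)/(2A)}\,d\mu_0\le8n^8\le(16n)^{4n}.
\]
Proposition~\ref{prop:upper} now gives
\[
(D^T)^2\le2560\,n^2\,\eps A\log(16n),
\qquad\text{so}\qquad
D^T\le51\,n\sqrt{\eps A\log(16n)} .
\]

To pass from $D^T$ to the diameter, consider a Reeb orbit on which $z_2=\dots=z_n=0$. Its length is at most $2\pi a_0a_1/b$. Since $\sum1/a_i>1$, we have $a_0\le n$, so this length is at most $2\pi\eps A$. Every point of $M$ is within distance $D^T$ of the orbit. Hence
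\[
\diam(M)\le2D^T+\pi\eps A\le105\,n\sqrt{\eps A\log(16n)} .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:examples}\textup{(b)}]
The numbers $s_0,\dots,s_{n-1}$ and $s_n-2=s_0\cdots s_{n-1}-1$ are pairwise coprime. The recursion $s_{k+1}-1=s_k(s_k-1)$ gives, by induction,
\[
\sum_{i<n}\frac1{s_i}=1-\frac1{s_n-1},\qquad s_n-1\ge2^{2^{n-1}} .
\]
Therefore
\[
\eps=\frac1{(s_n-1)(s_n-2)},
\]
and $0<\eps<n/a_n$. Since $\sum_{i<n}s_i\le\prod_{i<n}s_i=s_n-1$, we have $s_n-2\le A\le2(s_n-1)$. Thus
\[
\frac1{s_n}\le\eps A\le\frac3{s_n},
\]
and part (a) gives the assertion.
\end{proof}

\begin{remark}
A holomorphic function of charge $w>0$ has eigenvalue $w(w+2n-2)$. Proposition~\ref{prop:lower} and Lemma~\ref{lem:tubes}(ii) give the bound $\lambda_1\le16n^2(n+1)^2w$, which is only linear in $w$. So the first eigenfunction cannot come from a holomorphic function when the least charge is large, as anticipated in \cite[Section~3.1]{CJVXY}. For the seven-dimensional link with $\mathbf a=(2,3,7,83,85)$ considered there, the least positive charge of a holomorphic function is $w=13944$, and
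\[
\lambda_1\le6400\,w<w(w+6).
\]
\end{remark}

\begin{thebibliography}{99}

\bibitem{Baily}
W.~L. Baily, \emph{On the imbedding of $V$-manifolds in projective space}, Amer. J. Math. \textbf{79} (1957), 403--430.

\bibitem{Bar}
C.~B\"ar, \emph{Real Killing spinors and holonomy}, Comm. Math. Phys. \textbf{154} (1993), 509--521.

\bibitem{Birkar}
C.~Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. (2) \textbf{190} (2019), 345--463.

\bibitem{BG}
C.~P. Boyer and K.~Galicki, \emph{Sasakian Geometry}, Oxford University Press, 2008.

\bibitem{BGK}
C.~P. Boyer, K.~Galicki, and J.~Koll\'ar, \emph{Einstein metrics on spheres}, Ann. of Math. (2) \textbf{162} (2005), 557--580.

\bibitem{Brieskorn}
E.~Brieskorn, \emph{Beispiele zur Differentialtopologie von Singularit\"aten}, Invent. Math. \textbf{2} (1966), 1--14.

\bibitem{Cheng}
S.-Y. Cheng, \emph{Eigenvalue comparison theorems and its geometric applications}, Math. Z. \textbf{143} (1975), 289--297.

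\bibitem{CJVXY}
T.~C. Collins, D.~Jafferis, C.~Vafa, K.~Xu, and S.-T. Yau, \emph{On upper bounds in dimension gaps of CFT's}, arXiv:2201.03660.

\bibitem{EKA}
A.~El Kacimi-Alaoui, \emph{Op\'erateurs transversalement elliptiques sur un feuilletage riemannien et applications}, Compositio Math. \textbf{73} (1990), 57--106.

\bibitem{FGS}
X.~Fu, B.~Guo, and J.~Song, \emph{Geometric estimates for complex Monge--Amp\`ere equations}, J. Reine Angew. Math. \textbf{765} (2020), 69--99.

\bibitem{FO}
X.~Fu and Z.~Ouyang, \emph{Rigid and nonrigid isotropic nef classes on K3 surfaces}, arXiv:2609.33632.

\bibitem{GMSY}
J.~P. Gauntlett, D.~Martelli, J.~Sparks, and S.-T. Yau, \emph{Obstructions to the existence of Sasaki--Einstein metrics}, Comm. Math. Phys. \textbf{273} (2007), 803--827.

\bibitem{GK}
A.~Ghigi and J.~Koll\'ar, \emph{K\"ahler--Einstein metrics on orbifolds and Einstein metrics on spheres}, Comment. Math. Helv. \textbf{82} (2007), 877--902.

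\bibitem{GLLM}
C.~Gorodski, C.~Lange, A.~Lytchak, and R.~A.~E. Mendes, \emph{A diameter gap for quotients of the unit sphere}, J. Eur. Math. Soc. \textbf{25} (2023), 3767--3793.

\bibitem{Greenwald}
S.~J. Greenwald, \emph{Diameters of spherical Alexandrov spaces and curvature one orbifolds}, Indiana Univ. Math. J. \textbf{49} (2000), 1449--1479.

\bibitem{GPSS}
B.~Guo, D.~H. Phong, J.~Song, and J.~Sturm, \emph{Diameter estimates in K\"ahler geometry}, Comm. Pure Appl. Math. \textbf{77} (2024), 3520--3556.

\bibitem{KM}
J.~Koll\'ar and S.~Mori, \emph{Birational Geometry of Algebraic Varieties}, Cambridge University Press, 1998.

\bibitem{LY}
P.~Li and S.-T. Yau, \emph{Estimates of eigenvalues of a compact Riemannian manifold}, Proc. Sympos. Pure Math. \textbf{36} (1980), 205--239.

\bibitem{LST}
Y.~Liu, T.~Sano, and L.~Tasin, \emph{Infinitely many families of Sasaki--Einstein metrics on spheres}, arXiv:2203.08468.

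\bibitem{Tian87}
G.~Tian, \emph{On K\"ahler--Einstein metrics on certain K\"ahler manifolds with $C_1(M)>0$}, Invent. Math. \textbf{89} (1987), 225--246.

\bibitem{Tian90}
G.~Tian, \emph{On Calabi's conjecture for complex surfaces with positive first Chern class}, Invent. Math. \textbf{101} (1990), 101--172.

\bibitem{Totaro}
B.~Totaro, \emph{Klt varieties with conjecturally minimal volume}, Int. Math. Res. Not. IMRN (2024), 462--491.

\end{thebibliography}

\end{document}
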